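# Existence of minimizers for the sliding Plateau problem in dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** The compactness principle of De Lellis, Ghiraldin and Maggi produces a limit set for David's sliding Plateau problem. They conjectured that this set, after adding a null set, is a deformation of the initial set. For sets of dimension $n\ge3$ in $\mathbb R^{n+1}$, we prove this with a continuous deformation under weaker hypotheses than theirs. We obtain a Lipschitz deformation, and hence a minimizer in the original class, for every smooth solid boundary and for thin, possibly singular, boundaries lying on a convex hypersurface.

## 1. Introduction

Let $H\subset\mathbb R^{n+1}$ be compact and nonempty, and put $\Omega=\mathbb R^{n+1}\setminus H$. As in [DGM], let $\Sigma(H)$ be the set of Lipschitz self-maps of $\mathbb R^{n+1}$ that are homotopic to the identity through continuous maps sending $H$ into $H$. Fix a compact set $E_0$ with $\mathcal H^n(E_0\setminus H)<\infty$. The sliding Plateau problem [Da] asks whether
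$$a_{\rm Lip}=\inf\{\mathcal H^n(\varphi(E_0)\setminus H):\varphi\in\Sigma(H)\}$$
is attained.

Let $a_{\rm cont}\le a_{\rm Lip}$ be the same infimum over *continuous sliding deformations*. These are the end maps of homotopies $\varphi_t:E_0\to\mathbb R^{n+1}$ with $\varphi_0={\rm id}$ and $\varphi_t(E_0\cap H)\subset H$. David's class, in which the end map is Lipschitz on $E_0$, lies between the two.

### Previous results

De Lellis, Ghiraldin and Maggi apply their compactness principle [DGM, Theorem 2] to this problem. A subsequence of any minimizing sequence converges, as measures, to a sliding minimal set $K$ with $\mathcal H^n(K)=a_{\rm Lip}$ [DGM, Theorem 7]. This does not produce a minimizer in the original class. They conjecture [DGM, Remark 8] that $K$ together with a null set is a competitor, possibly under more requirements on $H$. Their theorem was extended to all codimensions in [DDG] and [La], with the same limitation.

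The attainment results known to me concern two-dimensional sets.

- Fang [Fa] treats sets in a $C^{1,\alpha}$ domain of $\mathbb R^3$ that contain its boundary.
- David and Labourie [DL] treat finite disjoint unions of closed $C^{1,\alpha}$ curves with "good access" to the complement of their convex hull. Their model case is that of curves on the boundary of a convex body in $\mathbb R^3$.

Both proofs use boundary regularity theorems, specific to dimension two, to construct a retraction onto the limit set. For comparisons between the infima of homological formulations, see [FFL].

### New results

Call $H$ *admissible* if one of the following holds:

- $H$ is a Lipschitz neighborhood retract;
- for every $\eta>0$, some $(1+\eta)$-Lipschitz element of $\Sigma(H)$ maps a neighborhood of $H$ into $H$.

The second condition is assumed in [DGM, Theorem 7].

Let $\mathcal S$ be the image of $H_1(\Omega\setminus E_0)$ in $H_1(\Omega)$. Call a relatively closed set $K\subset\Omega$ *spanning* if every loop in $\Omega\setminus K$ has its homology class in $\mathcal S$. This is the Harrison–Pugh condition of [DGM, Definition 3] for the family of embedded loops whose class is not in $\mathcal S$. Let $a_{\rm span}$ be the infimum of $\mathcal H^n$ over spanning sets.

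A *reduced minimizer* is a countably $n$-rectifiable spanning set $K$ with $\mathcal H^n(K)=a_{\rm span}$ that equals the support of $\mathcal H^n\llcorner K$ in $\Omega$. By [DGM, Theorems 2 and 4], reduced minimizers exist. Moreover, for any minimizing sequence of rectifiable spanning sets $K_j$, the support in $\Omega$ of any weak\* limit of $\mathcal H^n\llcorner K_j$ is one.

**Theorem 1.** *Let $n\ge3$ and let $H$ be admissible. Then $a_{\rm Lip}=a_{\rm cont}=a_{\rm span}$. For every reduced minimizer $K$ there is a continuous $\varphi:\mathbb R^{n+1}\to\mathbb R^{n+1}$, homotopic to the identity through maps sending $H$ into $H$, such that*
$$\varphi(E_0)\setminus H=K\cup N,\qquad N\text{ countably }(n-1)\text{-rectifiable}.\tag{1.1}$$
*In particular, $a_{\rm cont}$ is attained.*

**Theorem 2.** *Let $n\ge3$, and assume one of the following.*

- **(S)** *$H$ is a compact smooth $(n+1)$-dimensional submanifold with boundary.*
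- **(W)** *$H$ is a Lipschitz neighborhood retract of Assouad dimension less than $n$, contained in the boundary of a convex body $W$.*

*Then for every reduced minimizer $K$, (1.1) holds with some $\varphi\in\Sigma(H)$. In particular, $a_{\rm Lip}$ is attained.*

Write $\nu(A,s)$ for the largest cardinality of an $s$-separated subset of $A$. The dimension condition in (W) means that $\nu(H\cap B(x,r),s)\le C(r/s)^\beta$ for some $\beta<n$, all $x$ and all $s\le r$. Thus (W) covers all bi-Lipschitz copies in $\partial W$ of compact polyhedra of dimension at most $n-1$. Case (S) has no restriction on the shape or topology of $H$.

**Corollary 3.** *Let $n\ge3$, let $H$ be admissible with $\mathcal H^n(H)=0$, and let $K_0\subset\Omega$ be bounded, relatively closed, rectifiable and of finite measure. Let $K$ be a limit set of a minimizing sequence in $\{\varphi(K_0):\varphi\in\Sigma(H)\}$, as in [DGM, Theorem 7]. Then $K\cup N'=\varphi(K_0)$ for a null set $N'$ and a continuous sliding deformation $\varphi$. Under (W), one can take $\varphi\in\Sigma(H)$, as conjectured in [DGM, Remark 8].*

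The method does not apply to $n=2$. It also leaves open whether $\varphi$ can be Lipschitz for thin boundaries that do not satisfy (W).

### Method

We construct no retraction onto $K$. Following an idea of White [Wh] for mapping area, we use the Hurewicz theorem to reduce the problem to homology. The main new step is Theorem 4, which fills cycles inside a possibly wild set enlarged only by $(n-1)$-dimensional faces. Its nested perforated cubes are inspired by Kaufman [Ka] and Wenger–Young [WY]. The use of covering spaces goes back to Brakke [Br].

Standard results on varifolds are taken from [Si], and standard algebraic topology from [Sp]. Throughout, $m=n-1\ge2$, and $B(A,\delta)$ is the open $\delta$-neighborhood of $A$.

## 2. Spanning minimizers

We use Alexander duality in the following forms, all natural under inclusions. For compact $A$, we have $\check H^m(A)\cong H_1(\mathbb R^{n+1}\setminus A)$. For a compact polyhedron $A$ and an abelian group $\Gamma$,
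$$H_m(A;\Gamma)\cong{\rm Hom}(H_1(\mathbb R^{n+1}\setminus A),\Gamma),\qquad H_n(A;\Gamma)\cong\tilde H^0(\mathbb R^{n+1}\setminus A;\Gamma).\tag{2.1}$$
The first isomorphism is the linking number ${\rm lk}$.

Fix $\varpi\in\Sigma(H)$ mapping a neighborhood of $H$ into $H$. If $H$ is a Lipschitz neighborhood retract, take $\varpi={\rm id}$ on $H$. The identity of $H$ factors, up to homotopy, through a compact polyhedron. Hence $\check H^m(H)\cong H_1(\Omega)$ is finitely generated.

**Lemma 2.1.** *For every continuous sliding deformation $\varphi$, the set $\varphi(E_0)\setminus H$ is spanning. Hence $a_{\rm span}\le a_{\rm cont}$.*

*Proof.* A loop $\gamma$ avoiding $\varphi(E_0)\cup H$ is dual to a class $\xi\in\check H^m(\varphi(E_0)\cup H)$. By homotopy invariance, $\varphi^*\xi$ and $\xi|_H$ agree on $E_0\cap H$. By Mayer–Vietoris, $\xi|_H$ extends to $E_0\cup H$. Dually, $[\gamma]\in\mathcal S$. ∎

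From now on, $K$ is a reduced minimizer and $F=K\cup H$.

**Density bounds.** Flows preserving $\Omega$ preserve the spanning condition, so $K$ is a stationary varifold of unit density in $\Omega$. Monotonicity gives $\mathcal H^n(K\cap B(x,r))\ge\omega_nr^n$ when $x\in K$ and $B(x,r)\subset\Omega$. Thus $F$ is compact, and $K\subset{\rm conv}\,H$ by the convex hull property. By Allard's theorem, $K$ is a smooth hypersurface outside a relatively closed null set.

In case (S), $K$ is also stationary for vector fields tangent to $\partial H$. The free boundary monotonicity formula [GJ] then gives $\mathcal H^n(K\cap B(x,r))\ge cr^n$ for all $x\in K$ and all $r$ below a fixed radius.

If all loops in $B\cap\Omega$ are null-homotopic in $\Omega$, replacing $K\cap B$ by $\Omega\cap\partial B$ preserves spanning. Therefore $\mathcal H^n(K\cap B(x,r))\le Cr^n$ for balls in $\Omega$ and, in case (S), for all small balls.

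**Cylinder comparison.** Let $\mathcal Z$ be a closed cylinder whose top face misses $F$. Suppose that the vertical segment from each point of $\mathcal Z\cap\Omega$ to the top face lies in $\Omega$. Then
$$\mathcal H^n(K\cap\mathcal Z)\le\mathcal H^n(\Omega\cap\partial\mathcal Z\setminus\text{top face}).\tag{2.2}$$
Indeed, replace $K\cap\mathcal Z$ by $\Omega\cap\partial\mathcal Z$ minus the open top face. If a loop avoids the new set, pushing its part in $\mathcal Z$ vertically to the top gives a homotopic loop avoiding $K$.

**Regularity scale.** Let $\rho(x)\in[0,\infty]$ be the supremum of the radii $r$ for which the nearest point projection $p$ onto $F$ is single-valued and 2-Lipschitz on $B(x,r)$.

The map $p$ is 3-Lipschitz on $\{y:{\rm dist}(y,F)\le\rho(y)\}$. This is clear for two points with $|y-y'|<\max(\rho(y),\rho(y'))$. For other pairs, use $|p(y)-p(y')|\le|y-y'|+\rho(y)+\rho(y')$. Extend $p$ from this set to a Lipschitz map on $\mathbb R^{n+1}$. Then
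$$p={\rm id}\text{ on }F,\qquad p(B(a,\rho(a)/2))\subset F\quad(a\in F).\tag{2.3}$$
Put $Z_s=\{a\in F:\rho(a)\le s\}$.

**Lemma 2.2.** *For every $\varepsilon>0$ there are $\Lambda_*,r_*>0$ such that*
$$\nu(Z_s\cap B(x,r),s)\le\varepsilon(r/s)^n\qquad\text{whenever }\Lambda_*s\le r\le r_*,$$
*in each of these situations:*

- (a) *$B(x,4r)\subset\Omega$;*
- (b) *case (S), for all $x$;*
- (c) *case (W), for all $x$, even with $Z_s\cup H$ in place of $Z_s$.*

*Proof.* (a) For $t\ge1$, let $\vartheta(t)$ be the supremum of $(s/r)^n\nu(Z_s\cap B(x,r),s)$ over $B(x,4r)\subset\Omega$ and $r/s\ge t$. The density bounds show that $\vartheta$ is bounded. We prove that $\vartheta(t)\to0$ as $t\to\infty$.

Otherwise, there are rescalings $K_j$ of $K$, stationary in $B(0,4)$, numbers $s_j\to0$, and $s_j$-separated sets $A_j\subset K_j\cap B(0,1)$ with $\#A_j\ge\varepsilon s_j^{-n}$ and $\rho_j\le s_j$ on $A_j$. Pass to a subsequence. By Allard's compactness theorem, $K_j$ converges to a rectifiable varifold with weight $\mu$. The supports converge locally in Hausdorff distance, and $A_j$ converges to a compact set $A$. Since $\mathcal H^n(K_j\cap B(A_j,s_j))\ge c\varepsilon$, we have $\mu(A)>0$.

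Choose $a\in A$ at which $\mu$ has an approximate tangent plane, and choose $a_j\in A_j$ tending to $a$. Given $\eta>0$, the lower density bound gives a small $t>0$ such that $K_j\cap B(a,4t)$ lies within $2\eta t$ of this plane for large $j$. Apply (2.2) to the cylinder centered at $a_j$ with radius $t$ and half-height $4\eta t$. We get
$$\mathcal H^n(K_j\cap B(a_j,t))\le(1+C\eta)\omega_nt^n.$$
For small $\eta$, Allard's regularity theorem and elliptic estimates show that $K_j\cap B(a_j,ct)$ is a graph with curvature at most $C/t$. Hence $\rho_j(a_j)\ge c't$, a contradiction.

(b) Since $H$ is smooth, every point of $Z_s$ is within $4s$ of $K$ when $s$ is small. Argue as in (a), now with radii tending to zero. The limit $\mu$ is Ahlfors regular on its support, and $\mu(A)>0$. The rescalings of $H$ converge to a set $H_\infty$ that is empty or a half-space. The proof of (a) gives $\mu(A\setminus H_\infty)=0$, so $\mu(\partial H_\infty)>0$.

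Take $a\in{\rm spt}\,\mu$ at which $\partial H_\infty$ has $\mu$-density one. For small $t$ and large $j$, the set $K_j\cap B(a,4t)$ lies within $2\eta t$ of $\partial H_\infty$. Apply (2.2) to the cylinder centered at $a$ with radius $t$ and half-height $4\eta t$, with its bottom face inside the rescaled $H$. This gives $\mu(B(a,t))\le C\eta t^n$, which contradicts the lower density bound for small $\eta$.

(c) Points within $16s$ of $H$ contribute at most $C(r/s)^\beta$. Sort the other points by their distance to $H$: at least $r$ for $i=0$, and in $[2^{-i}r,2^{1-i}r)$ for $i\ge1$. The $i$-th class is covered by $C2^{i\beta}$ balls of radius $2^{-i-2}r$ whose fourfold dilates lie in $\Omega$. Thus the count, divided by $(r/s)^n$, is at most
$$C(s/r)^{n-\beta}+C\sum_{i:\ 2^{-i-2}r\ge s}2^{-i(n-\beta)}\vartheta(2^{-i-2}r/s).$$
This tends to zero as $r/s\to\infty$, by dominated convergence. ∎

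The next lemma adapts the elimination and blow-up method for minimal partitions [MT, TC].

**Lemma 2.3.** *In case (S), let $x_0\in\overline\Omega$ and let $B_*$ be a sufficiently small ball centered at $x_0$. Then some neighborhood of $x_0$ meets only finitely many components of $B_*\setminus F$.*

*Proof.* Call these components *chambers*. We first prove the following.

**(E)** For each $l$ there is $\varepsilon_l>0$ with this property. If $R$ is the union of all chambers except $U_1,\dots,U_l$, if $B(x,r)\subset B_*$, and if $|R\cap B(x,r)|<\varepsilon_lr^{n+1}$, then $R\cap B(x,r/2)=\emptyset$.

For $t<r$, put $R_t=R\cap B(x,t)$ and $v(t)=|R_t|$. Let $K^i$ be the set of smooth points of $K\cap B(x,t)$ having $U_i$ on one side and $R$ on the other. The complement in $\Omega$ of
$$K'=(K\setminus K^i)\cup(R\cap\partial B(x,t))$$
is the union of the open sets
$$U_i\cup K^i\cup R_t\qquad\text{and}\qquad\Omega\setminus\big(K\cup(R\cap\overline B(x,t))\big).$$
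Their intersection is the connected set $U_i$. Loops in the first are null-homotopic in $\Omega$, and loops in the second avoid $K$. By Mayer–Vietoris, $K'$ is spanning.

Hence $\mathcal H^n(K^i)\le v'(t)$ for almost every $t$, and the perimeter of $R_t$ in $\Omega$ is at most $(l+1)v'(t)$. The relative isoperimetric inequality gives $v^{n/(n+1)}\le C(l+1)v'$. If $v(r/2)>0$, integration over $(r/2,r)$ bounds $v(r)/r^{n+1}$ from below. This proves (E).

A *configuration* is a stationary $n$-varifold in $\mathbb R^{n+1}$, Ahlfors regular on its support, together with a partition of the complement of the support into open chambers satisfying (E) in all balls. Chambers need not be connected. A point is *wild* if each of its neighborhoods meets infinitely many chambers.

Configurations can be blown up at a point. Along a subsequence, the rescaled varifolds and their supports converge to a cone. After a diagonal extraction, any two points off the cone are either eventually in the same chamber or eventually in different ones. This defines the limit chambers.

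Every compact subset of a limit chamber eventually lies in a single chamber, and the cone has zero volume. Therefore (E) passes to the limit. If the center was wild, the origin is wild in the limit. Otherwise finitely many limit chambers would fill a ball about the origin up to a null set, and (E) for the rescalings would give a contradiction.

Suppose now that $x_0$ is wild. Blowing up $K$ in this way gives a configuration with wild origin. If $x_0\in\partial H$, the limit initially lives in a half-space and is stationary for fields tangent to the boundary hyperplane. In that case, add its mirror image and the hyperplane to the varifold, and unite each chamber with its mirror image. Stationarity then holds in $\mathbb R^{n+1}$, and (E) is preserved.

Among conical configurations with wild origin, choose one whose weight is invariant under translations by a subspace $L$ of maximal dimension. Its chambers are invariant under dilations and under $L$, so each meets the unit sphere of $L^\perp$. There are infinitely many chambers, so this compact sphere contains a wild point. Blowing up there increases $\dim L$, a contradiction. ∎

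## 3. Fillable cycles

A *grid* in $\mathbb R^M$ is the cubical complex with vertex set $r\mathbb Z^M$, where $1/r$ is a positive integer. Its *cubes* are its closed $M$-dimensional cells. Fix such a number $r_0$ and an integer $\Lambda\ge6$. Let $\mathcal D_k$ be the grid of side $r_k=r_0\Lambda^{-k}$. Chains of a grid are also regarded as chains of its refinements.

Let ${\rm Sk}$ be the union of all $m$-faces of all the $\mathcal D_k$. Write $\|\cdot\|$ for the sup norm and $\square(x,t)$ for its closed balls.

The model spaces below are bi-Lipschitz to compact polyhedra. Hence, if a Lipschitz map into one of them has a continuous extension over a compact polyhedron, it has a Lipschitz one.

**Lemma 3.1.** *Let $Y$ be an $(m-1)$-connected compact polyhedron. Let $I'$ be an $n$-cube with the interiors of finitely many disjoint interior subcubes removed. A Lipschitz map $h:\partial I'\to Y$ with $h_*[\partial I']=0$ in $H_m(Y)$ has a Lipschitz extension to $I'$.*

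*Proof.* The only obstruction lies in $H^n(I',\partial I';\pi_m(Y))\cong\pi_m(Y)$. Since $m\ge2$, the Hurewicz isomorphism identifies it with $h_*[\partial I']$. ∎

**Definition.** Let ${\rm Sk}\subset X\subset\mathbb R^M$. A cubical $m$-cycle $z$ with coefficients in an abelian group $\mathbb G$ is *fillable in $X$* if there are:

- a space $Y$, consisting of the $m$-skeleton of some $\mathcal D_k$ in a box containing ${\rm spt}\,z$, with finitely many round $m$-spheres attached at vertices;
- a continuous map $f:Y\to X$ that is the inclusion on the skeleton;
- finitely many Lipschitz maps $h_i:\partial[0,1]^n\to Y$ such that each $f\circ h_i$ extends continuously to a map $[0,1]^n\to X$, and $z$ is a $\mathbb G$-linear combination of the $[h_i]$ in $H_m(Y;\mathbb G)=\mathbb G\otimes H_m(Y)$.

It is *Lipschitz fillable* if $f$ and these extensions can be chosen Lipschitz.

Both properties are preserved by sums and by homomorphisms of coefficient groups. The boundary of a cubical $n$-chain supported in $X$ is Lipschitz fillable.

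Let $P\subset E$ be finite subcomplexes of a grid refined by $\mathcal D_0$. Assume that all cells of $E$ not in $P$ have dimension at most $n$. Put
$$\mathbb G=H^n(E,P;\mathbb Z),\qquad z=\sum_\sigma[\sigma^*]\,\partial\sigma.\tag{3.1}$$
Here $\sigma$ runs over the $n$-cells of $E$ not in $P$, and $\sigma^*$ is the dual cochain. The cycle $z$ bounds in $E$. It is supported in $P$, since the coefficient of an $m$-cell $\tau\not\subset P$ is $[\delta\tau^*]=0$.

**Lemma 3.2.** *If $P\subset X$ and $z$ is fillable in $X$, there is a continuous map $E\to X$ equal to the identity on $P$. If $z$ is Lipschitz fillable, this map can be chosen Lipschitz.*

*Proof.* Enlarge the box so that it contains $E$. Let $\mathcal N\subset H_m(Y)$ be generated by the $[h_i]$. The cochain $\sigma\mapsto[\partial\sigma]$ has a class in
$$H^n(E,P;H_m(Y)/\mathcal N)=\mathbb G\otimes(H_m(Y)/\mathcal N).$$
This class is the image of $z$, so it vanishes. Thus there is an $H_m(Y)$-valued $m$-cochain $d$, vanishing on $P$, with $[\partial\sigma]+d(\partial\sigma)\in\mathcal N$ for every $\sigma$.

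Modify the inclusion of the $m$-skeleton of $E$ into $Y$ by inserting a Lipschitz sphere of class $d(\tau)$ in each $m$-cell $\tau\not\subset P$. By Lemma 3.1, the new map extends over each $\sigma$ minus finitely many subcubes, with copies or reflected copies of the $h_i$ on their boundaries. Compose with $f$ and fill in these subcubes. ∎

**Lemma 3.3 (nesting).** *Consider a graded forest with finitely many vertices on each level. To a vertex $v$ of level $k$, associate a cube $I_v$ of fixed dimension and side $r_k$. For its children $w$, choose disjoint subcubes $J_w\subset{\rm int}\,I_v$, identified with $I_w$ by homotheties. Put $I'_v=I_v\setminus\bigcup_w{\rm int}\,J_w$.*

*Let $u_v:I'_v\to\mathbb R^M$ be continuous, with image of diameter at most $Cr_k$, and suppose $u_v|_{\partial J_w}=u_w|_{\partial I_w}$. Then the $u_v$ have continuous extensions $\bar u_v$ to $I_v$ with $\bar u_v|_{J_w}=\bar u_w$. Each value of $\bar u_v$ is a value of some $u_w$, or a limit of such values with levels tending to infinity.*

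*If all the homotheties are isometries and all the $u_v$ are $L$-Lipschitz, then the $\bar u_v$ are $L$-Lipschitz.*

*Proof.* Extend each $u_w$ of level $l$ to $I_w$, with values in the convex hull of its image, by Tietze's or Kirszbraun's theorem. Gluing gives continuous maps $u_v^{(l)}$ on the cubes of lower level. We have $|u_v^{(l+1)}-u_v^{(l)}|\le C'r_l$, and the uniform limits have the stated properties. In the Lipschitz case, $u_v^{(l)}$ is $L$-Lipschitz on finitely many closed sets covering the convex set $I_v$, hence on $I_v$. ∎

## 4. The filling theorem

**Theorem 4.** *Let $\Gamma=\mathbb Z/q\mathbb Z$ with $q\ge0$. Let $A_0\supset A_1\supset\cdots$, where $A_k$ is a finite union of cubes of $\mathcal D_k$, and let $X\supset{\rm Sk}\cup\bigcap_kA_k$.*

*Let $B_k$ be an $n$-chain of $\mathcal D_k$. Let $G_k$ and $S_k$ be chains of $\mathcal D_{k+1}$ of dimensions $n$ and $n+1$. Assume that all have coefficients in $\Gamma$ and support in $A_k$, that ${\rm spt}\,G_k\subset X$, and that*
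$$B_k=B_{k+1}+G_k+\partial S_k.\tag{4.1}$$

(a) *The cycle $\partial B_0$ is fillable in $X$.*

(b) *There is $\varepsilon_0=\varepsilon_0(M)>0$ such that $\partial B_0$ is Lipschitz fillable in $X$ if $\Lambda\ge1/\varepsilon_0$ and the following hold. Call the lowest corners of the cubes of $A_k$ the nodes of level $k$.*

- (i) *Every box $\square(x,3r_k)$ contains at most $\varepsilon_0\Lambda^n$ nodes of level $k+1$.*
- (ii) *For each node $a$ of level $0$, the chains $B_k,G_k,S_k$ have integer lifts that obey the same support conditions, have coefficients bounded independently of $k$, and satisfy (4.1) on all faces contained in $\square(a,6r_0)$.*

*Proof.* We use one construction for both parts.

**Step 1: two forests.** Order the nodes of level $0$ arbitrarily, and suppose level $k$ has been ordered. For each node $x$ of level $k$, averaging gives $t_x\in[r_k,2r_k]$ such that at most a fraction $12/\Lambda$ of the level $k+1$ nodes $y\in\square(x,3r_k)$ satisfy
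$$\big|\|y-x\|-t_x\big|\le6r_{k+1}.\tag{4.2}$$
The *parent* $y^\uparrow$ of a node $y$ of level $k+1$ is the first $x$ with $\|y-x\|\le t_x$. It exists because $A_{k+1}\subset A_k$. Order level $k+1$ so that $y\mapsto y^\uparrow$ is nondecreasing. The *root* of a node is its ancestor of level $0$; it lies within $3r_0$ of the node.

A *pair* of level $k$ is $(x,y)$, where $x<y$ are nodes of level $k$ with $\|x-y\|\le6r_k$. If $x^\uparrow\ne y^\uparrow$, then $(x^\uparrow,y^\uparrow)$ is again a pair, called the parent of $(x,y)$. Otherwise $(x,y)$ has no parent.

In part (a), mark every node. In part (b), mark the entries of those pairs whose two entries have different roots. In both cases, the parent of a marked node is marked.

An *edge* is a pair, or a singleton $(x)$ with $x$ marked. The parent of $(x)$ is $(x^\uparrow)$. Let $v_e$ be the first entry of the edge $e$. Define incidence numbers by
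$$[x:(x,y)]=1,\qquad[y:(x,y)]=-1,\qquad[x:(x)]=q,$$
and let all others be zero. For $x$ of level $k$ and $e'$ of level $k+1$,
$$\sum_{y^\uparrow=x}[y:e']=[x:e'^{\uparrow}],\tag{4.3}$$
where the right side is zero if $e'$ has no parent.

Under (i), each node has at most $\varepsilon_0\Lambda^n$ children, and each edge has at most $C(M)\varepsilon_0\Lambda^m$ children. Indeed, if $(x',y')$ is a child of $(x,y)$, then $\|x'-x\|\le t_x<\|y'-x\|$. So $x'$ satisfies (4.2), and there are at most $13^M$ choices of $y'$ for each $x'$. For singletons, note that each marked child of $x$ is an entry of a child of one of the at most $13^M$ pairs containing $x$.

**Step 2: local chains.** Assign each face of $\mathcal D_k$ or $\mathcal D_{k+1}$ lying in $A_k$ to one cube of $A_k$ containing it. For a node $x$ of level $k$, let $b_x,g_x,s_x$ be the parts of integer lifts of $B_k,G_k,S_k$ assigned to its cube. In part (a), use any lifts with unchanged supports. In part (b), use the lifts given by (ii) for the root of $x$. Put
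$$c_x=b_x-g_x-\partial s_x-\sum_{y^\uparrow=x}b_y.$$
This chain is supported in $\square(x,3r_k)$. By (4.1), the sum $\sum_xc_x$ over level $k$ vanishes modulo $q$.

In part (b), suppose that all nodes $x$ of level $k$ with $\tau\subset\square(x,3r_k)$ have the same root. Then (ii) shows that the coefficient of the face $\tau$ in $\sum_xc_x$ is zero. If they do not all have the same root, one of them is marked. In both parts we can therefore write
$$\sum_xc_x=q\sum_{x\text{ marked}}c_{(x)},$$
with integer chains $c_{(x)}$ supported in $\square(x,3r_k)$. Put $c_{(x)}=0$ if $q=0$ or $x$ is unmarked.

For an $n$-face $\tau$ of $\mathcal D_{k+1}$, let $x_1<\dots<x_l$ be the nodes for which $\tau$ occurs in $c_x-qc_{(x)}$. Its coefficients $a_1,\dots,a_l$ sum to zero. For $i<l$, assign $a_i\tau$ to the pair $(x_i,x_l)$. Summing over $\tau$ defines a chain $c_e$ for each pair $e$. For all edges and nodes of level $k$ we now have
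$${\rm spt}\,c_e\subset\square(v_e,3r_k),\qquad c_x=\sum_e[x:e]\,c_e.\tag{4.4}$$
In part (b), all these chains have coefficients bounded independently of $k$.

**Step 3: a sphere for each edge.** For an edge $e$ of level $k$, let $I_e$ be an $m$-cube of side $r_k$ and let $\mathbb S_e$ be a round $m$-sphere of radius $r_k$. Identify $\mathbb S_e$ with $I_e/\partial I_e$ by a rescaling of one fixed Lipschitz quotient map that is a diffeomorphism on the interior.

Let $Y_k$ be the $m$-skeleton of $\mathcal D_k$ with each $\mathbb S_e$ of level $k$ attached at $v_e$. For a vertex $x$ and a positive multiple $t$ of $r_k$, let $Y_k(x,t)$ consist of the skeleton in $\square(x,t)$ and the spheres attached there. This space is $(m-1)$-connected.

For each edge $e$ of level $k$, choose a Lipschitz map $\kappa_e:I_e\to Y_{k+1}(v_e,3r_k)$ with the following properties.

- It equals $v_e$ outside the concentric cube $\frac12I_e$, and
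$$[\kappa_e]=\partial c_e+\sum_{e'^{\uparrow}=e}[\mathbb S_{e'}].\tag{4.5}$$
- On disjoint subcubes $J_{e'}$, one for each child $e'$, it is a homothety onto $I_{e'}$ followed by the quotient map.
- It maps the rest of $I_e$ into the skeleton.

To construct it, take disjoint cubes $2J_{e'}$ and one further cube inside $\frac12I_e$. On the further cube, use a based representative of $\partial c_e$, given by the Hurewicz theorem. Map each shell $2J_{e'}\setminus J_{e'}$ onto a path in the skeleton from $v_e$ to $v_{e'}$.

These maps and the inclusions of skeleta define $\kappa:Y_k\to Y_{k+1}$. It sends $Y_k(x,6r_k)$ into $Y_{k+1}(x,9r_k)$.

Apply Lemma 3.3 to the forest of edges and the maps $\kappa_e|_{I'_e}$. This gives continuous maps $f_k:Y_k\to\mathbb R^M$, equal to the inclusion on the skeleton, such that
$$f_k=f_{k+1}\circ\kappa,\qquad f_k(\mathbb S_e)\subset\square(v_e,Cr_k).\tag{4.6}$$
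The limit values in Lemma 3.3 lie in $\bigcap_lA_l$. Hence $f_k(Y_k)\subset X$.

**Step 4: a disc for each node.** For a node $x$ of level $k$, let $I_x$ be an $n$-cube of side $r_k$. Choose a Lipschitz map $h_x:\partial I_x\to Y_k(x,6r_k)$ with
$$[h_x]=\partial b_x-\sum_e[x:e]\,[\mathbb S_e].$$
By (4.3), (4.4) and (4.5),
$$[\kappa\circ h_x]-\sum_{y^\uparrow=x}[h_y]=\partial b_x-\partial c_x-\sum_{y^\uparrow=x}\partial b_y=\partial g_x.$$
This class vanishes in the $(m-1)$-connected space $Y_{k+1}(x,9r_k)\cup{\rm spt}\,g_x$.

Choose disjoint subcubes $J_y\subset{\rm int}\,I_x$ for the children $y$ of $x$. Lemma 3.1 gives a Lipschitz map $\Phi_x$ from $I'_x$ to that space, equal to $\kappa\circ h_x$ on $\partial I_x$ and to $h_y$ on $\partial J_y$.

Extend $f_{k+1}$ by the inclusion on ${\rm spt}\,g_x$, and put $u_x=f_{k+1}\circ\Phi_x$. Its image lies in $X\cap\square(x,Cr_k)$. By (4.6), its boundary values are $f_k\circ h_x$ on $\partial I_x$ and $f_{k+1}\circ h_y$ on $\partial J_y$. Lemma 3.3 therefore extends $f_k\circ h_x$ to a continuous map $I_x\to X$.

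Finally, sum over the nodes of level $0$:
$$\sum_x[h_x]=\sum_x\partial b_x-q\sum_{x\text{ marked}}[\mathbb S_{(x)}].$$
Modulo $q$, this is $\partial B_0$. Part (a) follows.

**Step 5: Lipschitz bounds.** In part (b), choose $\varepsilon_0(M)$ small enough that the counts in Step 1 leave room to give every $J_{e'}$ and every $J_y$ side exactly $r_{k+1}$. All the homotheties are then isometries.

Translate $v_e$ or $x$ to the origin and rescale by $1/r_k$. The data defining $\kappa_e$ or $h_x$ are then edges, parent relations and chains with bounded coefficients in a bounded part of a fixed grid. There are only finitely many possibilities. Choose the maps and the subcubes to depend only on these normalized data.

The normalized extension problems for $\Phi_x$ then also form a finite set. Fix one solution of each. All the maps $\kappa_e,h_x,\Phi_x$ are now $L$-Lipschitz for a single constant $L$, with the length metrics on their targets.

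By Lemma 3.3, the maps on $I_e$ built in Step 3 are $L$-Lipschitz. They are constant outside $\frac12I_e$, so they descend to $CL$-Lipschitz maps on $\mathbb S_e$. Hence the $f_k$, and then the $u_x$, are uniformly Lipschitz. A second application of Lemma 3.3 shows that the extensions in Step 4 are Lipschitz. ∎

## 5. Proof of Theorem 1

**Lemma 5.1.** *Let $U$ be a neighborhood of $H$. There are a cubical pair $(E,P)$ as in (3.1) and a Lipschitz self-map $\psi$ of $\mathbb R^{n+1}$ such that:*

- *$H\subset P\subset U$, $\varpi(P)\subset H$, $\psi={\rm id}$ on $H$, and $\psi(E_0)\subset E$;*
- *the singular cycle $\bar z=\varpi_\#z$ in $H$ is homologous to $z$ in $U$;*
- *${\rm lk}(\bar z,\cdot):H_1(\Omega)\to\mathbb G$ vanishes on $\mathcal S$.*

*Proof.* Choose finitely many loops avoiding $E_0\cup H$ that generate $\mathcal S$. In a fine grid, let $P$ be the union of the cubes meeting $H$. Let $E$ be $P$ together with the boundaries of the other cubes meeting $E_0$. Each of these other cubes contains a ball missing $E_0$. Radial projection from its center, modified inside the ball, defines $\psi$ on that cube. Elsewhere put $\psi={\rm id}$.

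If the grid is fine enough, then $E$ avoids the loops and $\varpi(P)\subset H$. Also, the homotopy from the identity to $\varpi$ keeps $P$ inside $U$ and away from the loops. Since $z$ bounds in $E$, both $z$ and $\bar z$ have zero linking number with each loop. ∎

Fix such a pair, and let $r_0$ be the side of its grid. Let $F_k$ be the union of the grid cubes of side $r_k$ meeting $F$. Since $K$ is spanning, (2.1) shows that $\bar z$ bounds in every $F_k$.

**The mapping cylinder.** Put $M=2n+3$ and $\iota(x)=(x,0,0)$, and define
$$\hat F=\iota(F)\cup\{((1-t)\varpi(x),\,tx,\,t):x\in P,\ 0\le t\le1\}\subset\mathbb R^M.$$
This is the mapping cylinder of $\varpi:P\to F$. Identify $E$ and $P$ with their images under $x\mapsto(0,x,1)$.

Define $\Pi:\hat F\to F$ by $\Pi(a,b,t)=a+t\varpi(b/t)$, with value $a$ when $t=0$. This map is Lipschitz and equals $\varpi$ on $P$, and $\iota\circ\Pi$ is homotopic to the identity of $\hat F$. Extend $\Pi$ to a Lipschitz map $\mathbb R^M\to\mathbb R^{n+1}$. Let $A_k$ be the union of the cubes of $\mathcal D_k$ meeting $\hat F$.

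**Compatible chains.** Write $\mathbb G$ as a finite direct sum of cyclic groups. Work with one summand $\Gamma$ and the corresponding component of $z$. This cycle is homologous in $\hat F$ to $\iota_\#\bar z$, so it bounds in every $A_k$.

For fixed $k$, the images of $H_n(F_l;\Gamma)$ in $H_n(F_k;\Gamma)$ stabilize as $l\to\infty$. Indeed, by (2.1), the image depends only on which of the finitely many components of $\mathbb R^{n+1}\setminus F_k$ are joined outside $F_l$.

The images of $H_n(A_l;\Gamma)$ in $H_n(A_k;\Gamma)$ also stabilize, because they interleave with those of $H_n(F_l;\Gamma)$. To see this, note that $\iota(F_l)\subset A_l$. Conversely, for large $l'$ we have $\Pi(A_{l'})\subset F_l$, and $\iota\circ\Pi|_{A_{l'}}$ is homotopic in $A_k$ to the inclusion.

Let $P^{(m)}$ be the $m$-skeleton of $P$, and let $\mathcal T_k\subset H_n(A_k,P^{(m)};\Gamma)$ be the nonempty set of classes with boundary $z$. The images of $\mathcal T_l$ in $\mathcal T_k$ are nested cosets of the subgroups just considered, so they stabilize. The maps between the stable images are onto. Hence $\varprojlim\mathcal T_k\ne\emptyset$.

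Cubical representatives of a compatible sequence give chains $B_k,S_k$ in $A_k$ with
$$\partial B_k=z,\qquad B_k=B_{k+1}+\partial S_k.$$

**The continuous minimizer.** Apply Theorem 4(a) to each summand, with $G_k=0$. It shows that $z$ is fillable in $\hat F\cup{\rm Sk}$. Lemma 3.2 gives a continuous $g:E\to\hat F\cup{\rm Sk}$ fixing $P$. Extend $g$ continuously to $\mathbb R^{n+1}$, and put $\varphi=\Pi\circ g\circ\psi$.

On $H$ we have $\varphi=\varpi$, so the linear homotopy from $\varpi$ to $\varphi$ sends $H$ into $H$. Moreover,
$$\varphi(E_0)\subset F\cup\Pi({\rm Sk}).\tag{5.1}$$
The set $\Pi({\rm Sk})$ is countably $(n-1)$-rectifiable. By Lemma 2.1, $\mathcal H^n(\varphi(E_0)\setminus H)\ge\mathcal H^n(K)$. Thus the compact set $\varphi(E_0)$ contains almost all of $K$. Since $K$ is reduced, it contains $K$. This proves (1.1) and $a_{\rm cont}=a_{\rm span}$.

**The Lipschitz infimum.** Given $\eta>0$, there are $\varpi'\in\Sigma(H)$ and $\delta>0$ with
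$$\varpi'(B(H,\delta))\subset H,\qquad\mathcal H^n(\varpi'(K))\le\mathcal H^n(K)+\eta.$$
This is immediate under the second admissibility condition. Under the first, interpolate between $\varpi$ on $B(H,\delta)$ and the identity outside $B(H,2\delta)$. The Lipschitz constants stay bounded as $\delta\to0$, while $\mathcal H^n(K\cap B(H,2\delta))\to0$.

Let $X_k$ be the union of $P$, ${\rm Sk}$ and the $n$-skeleton of $A_k$. The cycle $z$ bounds a cubical chain in $X_k$. So Lemma 3.2 gives a Lipschitz $g_k:E\to X_k$ fixing $P$. Extend it, and put
$$\varphi_k=\varpi'\circ p\circ\Pi\circ g_k\circ\psi.$$
This map agrees with $\varpi'\circ\varpi$ on $H$, so it belongs to $\Sigma(H)$.

For each cube $Q$ of $A_k$, choose $a\in Q\cap\hat F$ and put $b=\Pi(a)$. Then $\Pi(Q)\subset B(b,Cr_k)$. There are three cases.

- If $b\in B(H,\delta/2)$, then $p\Pi(Q)\subset B(H,\delta)$ for large $k$.
- If $b\notin Z_{2Cr_k}$, then $p\Pi(Q)\subset F$ by (2.3).
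- Otherwise, $a=\iota(b)$ with $b\in Z_{2Cr_k}\setminus B(H,\delta/2)$. By Lemma 2.2(a), there are $o(r_k^{-n})$ such cubes. Their $n$-faces have total measure $o(1)$.

Consequently $\mathcal H^n(\varphi_k(E_0)\setminus H)\le\mathcal H^n(K)+\eta+o(1)$. Hence $a_{\rm Lip}\le a_{\rm span}$, and Theorem 1 is proved. ∎

## 6. Proof of Theorem 2

Now $M=n+1$, and we use new choices of $\hat F$ and $\Pi$.

### 6.1. Geometric preparation

In each case we construct a diffeomorphism $\Theta$ and a map $\Pi$, both Lipschitz self-maps of $\mathbb R^{n+1}$, and a compact set $\hat F\supset H^*:=\Theta(H)$. Put $V=\Pi^{-1}(F)$. Call a cube *bad* if it meets $\hat F$ and is not contained in $V$. We need three properties.

- **(P1)** $\Pi\circ\Theta\in\Sigma(H)$, $\hat F\subset V$, and $H^*\subset{\rm int}\,V$.
- **(P2)** A bad cube of side $r$ lies within $Cr$ of $Z_{Cr}$ in case (S), and within $Cr$ of $Z_{Cr}\cup H$ in case (W).
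- **(P3)** Let $\Gamma$ be cyclic, and let $\alpha:H_1(\mathbb R^{n+1}\setminus H^*)\to\Gamma$ vanish on $\Theta_*\mathcal S$. The principal $\Gamma$-covering of $\mathbb R^{n+1}\setminus H^*$ with monodromy $\alpha$ has a set-theoretic section $w$ that is continuous off $\hat F$. Near each point, $w$ takes finitely many values in a local trivialization.

**Case (S).** Let $\Theta_t$ be the flow of a compactly supported smooth vector field pointing strictly into $H$ along $\partial H$. Put $\Theta=\Theta_1$, $\hat F=F$ and $\Pi=p$. Then (P1) and (P2) follow from (2.3).

A loop $\gamma$ avoiding $F$ has its class in $\mathcal S$, and the homotopy $\Theta_t\gamma$ avoids $H^*$. Thus $\alpha(\gamma)=0$, and there is a continuous section off $F$. By Lemma 2.3, it takes finitely many values near each point. Extend it over $F\setminus H^*$ using sections over a locally finite family of balls. This proves (P3).

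**Case (W).** Assume $0\in{\rm int}\,W$, and recall that $K\subset W$. Put
$$\Theta(x)=2x,\qquad\hat H=\{\lambda h:h\in H,\ 1\le\lambda\le2\},\qquad\hat F=K\cup\hat H.$$
Let ${\rm rad}:\mathbb R^{n+1}\to W$ be the radial retraction, which is Lipschitz. Choose $\delta_0>0$ with $\varpi(B(H,2\delta_0))\subset H$, and set
$$V_1=\{x:{\rm dist}({\rm rad}\,x,H)\le\min(\delta_0,{\rm dist}(x,W))\}.$$
Define $\Pi_1={\rm id}$ on $W$ and $\Pi_1=\varpi\circ{\rm rad}$ on $V_1$. For $x\in V_1$ and $y\in W$,
$$|\varpi({\rm rad}\,x)-y|\le C\,{\rm dist}({\rm rad}\,x,H)+|{\rm rad}\,x-{\rm rad}\,y|\le C'|x-y|.$$
So $\Pi_1$ is well defined and Lipschitz. Extend it to $\mathbb R^{n+1}$, and put $\Pi=p\circ\Pi_1$.

For $a\in K$, (2.3) gives $B(a,c\rho(a))\subset V$. For $a\in\hat H$, we have ${\rm dist}(a,W)\ge c\,{\rm dist}(a,H)$, and therefore $B(a,c'{\rm dist}(a,H))\subset V_1\subset V$. Also $\Pi\circ\Theta={\rm id}$ on $H$. These facts give (P1) and (P2).

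If a loop $\gamma$ avoids $\hat F$, the loops $\lambda\gamma$ with $1\le\lambda\le2$ avoid $2H$. Hence $\alpha(\gamma)=0$. Choose a continuous section $w$ on the unbounded component $D$ of $\mathbb R^{n+1}\setminus\hat F$. The rest of $\mathbb R^{n+1}\setminus2H$ lies in ${\rm int}(2W)$. Trivialize the covering over the star-shaped set $2W\setminus2H$, and put $w=0$ off $D$.

Every point of $D\cap2W$ can be joined within $D\cap2W$ to $\partial(2W)\setminus2H$. This last set has finitely many components, by Alexander duality in the sphere and finite generation of $\check H^m(H)$. Thus $w$ takes finitely many values on $2W\setminus2H$. It is continuous near every point of its domain outside ${\rm int}(2W)$. This proves (P3).

### 6.2. Construction of the map

Choose a finite union of grid cubes $P_1\subset V$ that is a neighborhood of $H^*$. Apply Lemma 5.1 to $\Theta(E_0)$ and $H^*$, with $U=P_1$. This gives $E,P,\psi,z,\bar z$.

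Let $\mathcal D_0$ refine the grids of $E$ and $P_1$, and let $A_k$ be the union of the bad cubes of $\mathcal D_k$. These sets decrease, and $\bigcap_kA_k\subset\hat F\subset V$. By (P2) and Lemma 2.2, we can fix $\Lambda\ge1/\varepsilon_0$ and then $r_0$ small so that hypothesis (i) of Theorem 4 holds. By (P1), we may also assume that $\square(a,10r_0)$ misses $H^*$ for every $a\in A_0$.

We claim that $z$ is Lipschitz fillable in $X=V\cup{\rm Sk}$. It suffices to treat its component in one cyclic summand $\Gamma=\mathbb Z/q\mathbb Z$ of $\mathbb G$. Let $w$ be given by (P3) for $\alpha={\rm lk}(\bar z,\cdot)$. Write $w(Q)$ for its value at the center of the cube $Q$.

**Jump chains.** Define an $n$-chain $T_k$ of $\mathcal D_k$ as follows. If both cubes adjacent to a face miss $H^*$, trivialize the covering over their union, and give the face its coefficient in $\partial\sum_Qw(Q)Q$. This coefficient is the jump of $w$, so it does not depend on the trivialization. Give all other faces coefficient zero.

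The chain $T_k$ is carried by faces of cubes meeting $\hat F$. Its boundary is carried by faces of cubes meeting $H^*$, and so lies in $P_1$.

Every loop outside $P_1$ is homotopic there to a loop through centers of successively adjacent cubes of $\mathcal D_0$. Its intersection number with $T_0$ is the sum of the jumps of $w$ along it. Up to a universal sign, this sum is the monodromy $\alpha$. By (2.1), for the appropriate sign, $z\pm\partial T_0$ bounds a cubical chain in $P_1\subset V$.

Let $B_k$ be the part of $T_k$ carried by faces of bad cubes of $\mathcal D_k$. Then $T_0-B_0$ is supported in $V$. It remains to show that $\partial B_0$ is Lipschitz fillable.

**Checking the hypotheses of Theorem 4.** Put
$$S_k=\sum_Q\sum_{Q'\subset Q}(w(Q)-w(Q'))\,Q',\qquad G_k=B_k-B_{k+1}-\partial S_k.$$
Here $Q$ runs over the bad cubes of $\mathcal D_k$, and $Q'$ over the cubes of $\mathcal D_{k+1}$. These chains are supported in $A_k$ and satisfy (4.1).

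We show that ${\rm spt}\,G_k\subset V$. Let $\tau\subset A_k$ be an $n$-face of $\mathcal D_{k+1}$ not contained in $V$. Every cube of $\mathcal D_k$ or $\mathcal D_{k+1}$ containing $\tau$ either is bad or misses $\hat F$. In the latter case, $w$ is constant on it. It follows that the coefficients of $\tau$ in $B_k$, $B_{k+1}$ and $\partial S_k$ equal its coefficients in $T_k$, $T_{k+1}$ and $T_k-T_{k+1}$, respectively. Its coefficient in $G_k$ is therefore zero.

For (ii), let $a$ be a node of level $0$, and trivialize the covering over $\square(a,10r_0)$. By (P3) and compactness, $w$ takes finitely many values there.

If $q=0$, finitely many such boxes cover $A_0$, so all coefficients are bounded and (ii) holds.

If $q>0$, lift $w$ on this box to a function with values in $\{0,\dots,q-1\}$. The lift is still locally constant off $\hat F$. The same formulas and the same argument give bounded integer lifts of $B_k,G_k,S_k$ on the cells in $\square(a,8r_0)$. They have the required supports and satisfy (4.1) in $\square(a,6r_0)$. On all other cells, lift the coefficients to $\{0,\dots,q-1\}$. This proves (ii).

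Theorem 4(b) now proves the claim.

**Conclusion.** Lemma 3.2 gives a Lipschitz map $g:E\to V\cup{\rm Sk}$ fixing $P$. Extend it to $\mathbb R^{n+1}$, and put
$$\varphi=\Pi\circ g\circ\psi\circ\Theta.$$
This map is Lipschitz and agrees with $\Pi\circ\Theta$ on $H$, so $\varphi\in\Sigma(H)$. It satisfies $\varphi(E_0)\subset F\cup\Pi({\rm Sk})$. The argument following (5.1) gives (1.1). ∎

*Proof of Corollary 3.* Put $E_0=\overline{K_0}$. Then $\varphi(E_0)\setminus H=\varphi(K_0)\setminus H$ for every sliding deformation $\varphi$. By Lemma 2.1 and Theorem 1, the parts in $\Omega$ of the given minimizing sequence form a minimizing sequence of rectifiable spanning sets. Its limit set $K$ is therefore a reduced minimizer. Apply Theorem 1 or Theorem 2, and take $N'=\varphi(K_0)\setminus K\subset N\cup H$. ∎
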